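\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,esint,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\mass}{\mathbf M}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\bN}{\mathbf N}
\newcommand{\bW}{\mathbf W}
\newcommand{\bE}{\mathbf E}
\newcommand{\be}{\mathbf e}
\newcommand{\bmm}{\mathbf m}
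\newcommand{\fB}{\mathfrak B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Err}{\mathrm{Err}}

\title[Optimal smoothness for $2$-dimensional currents]{Regularity of $2$-dimensional minimizing and semicalibrated currents under optimal smoothness assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $2$-dimensional integral current has discrete singular set if it minimizes area in a $C^{1,1}$ submanifold or for a $C^{1,1}$ metric, or if it is semicalibrated by a Lipschitz form in a Lipschitz metric. This was known for $C^{3,\eps}$ submanifolds and $C^{2,\eps}$ forms. An example shows that none of our exponents can be lowered. The proof uses no center manifold.
\end{abstract}

\maketitle

Chang \cite{Ch}, relying on Almgren's monograph \cite{Alm}, showed that the interior singularities of a $2$-dimensional area-minimizing current are isolated. De Lellis, Spadaro and Spolaor \cite{DSS1,DSS2,DSS3,DSS4} gave a complete proof and extended the result to semicalibrated currents and to spherical cross-sections of minimizing cones. Special cases had been treated with pseudoholomorphic methods in \cite{RT,BR}. The main theorem of \cite{DSS4} requires an ambient submanifold of class $C^{3,\eps}$ and a semicalibration of class $C^{2,\eps}$, and to our knowledge these assumptions have not been weakened since. The recent progress on flat singularities in \cite{KW,OA} goes in other directions, namely fine structure in higher dimension and stationary varifolds.

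Much less smoothness suffices for surfaces which are given as parametrized disks: see Micallef and White \cite{MW} and, for Lipschitz almost complex structures, Ivashkovich and Shevchishin \cite{IS}. A current, however, is not known in advance to have finite topology. In this note we find the optimal assumptions for currents in the H\"older scale.

\begin{definition}\label{d:classes}
Let $g$ be a Riemannian metric on an open set $U\subset\R^{2+n}$, with mass $\mass_g$, and let $T$ be a $2$-dimensional integral current in $U$. We consider two situations.
\begin{itemize}
\item[(a)] $g=\Phi^\sharp G$, where $\Phi$ is a $C^{1,1}$ immersion into an open subset of $\R^N$ carrying a $C^{1,1}$ metric $G$, and $\mass_g(T)\le\mass_g(T+\partial R)$ for every integral current $R$ with compact support in $U$.
\item[(b)] $g$ is Lipschitz and $T$ is semicalibrated by a Lipschitz $2$-form $\omega$: the $g$-comass of $\omega$ is at most $1$ and $\omega(\vec T)=|\vec T|_g$ holds $\|T\|$-a.e.
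\end{itemize}
\end{definition}

Case (a) contains $C^{1,1}$ submanifolds of euclidean space and abstract $C^{1,1}$ metrics. A point of $\spt T\setminus\spt\partial T$ is \emph{regular} if near it $T$ is a constant multiple of an embedded $C^1$ surface. The remaining points of that set form $\mathrm{Sing}(T)$.

\begin{theorem}\label{t:main}
In both cases of Definition \ref{d:classes}, $\mathrm{Sing}(T)$ is discrete. More precisely, near any $p\in\spt T\setminus\spt\partial T$ the current $T$ is a sum, with positive integer multiplicities, of finitely many branched disks which meet only at $p$ and are embedded away from $p$. In suitable affine coordinates centered at $p$, each of them is the graph of a function $\bar u$ over a finite cover of a punctured disk, with $|\bar u|+|x||D\bar u|\le C|x|^{1+\alpha}$ for some $\alpha>0$ and with $D\bar u$ locally log-Lipschitz.
\end{theorem}

In particular, the conclusion of \cite[Theorem 0.2]{DSS4} holds for all the currents of \cite[Definition 0.1]{DSS4}, without further smoothness. (Cross-sections of cones, the third class considered there, involve no smoothness assumption and we do not discuss them.) Every Lipschitz almost complex structure has a Lipschitz Hermitian metric, so case (b) also gives the following.

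\begin{corollary}
If $J$ is a Lipschitz almost complex structure, every $2$-dimensional integral cycle whose tangent planes are positively oriented $J$-complex lines is a $J$-holomorphic curve with isolated singularities.
\end{corollary}

None of the assumptions on $\Phi$, $G$, $g$ and $\omega$ can be relaxed in the H\"older scale.

\begin{theorem}\label{t:sharp}
There is an integral cycle $T$ in a neighborhood of $0\in\R^3$ whose singular set is a segment and which has the following properties. The stated regularity holds for all $\alpha<1$ simultaneously.
\begin{itemize}
\item[(i)] $T$ minimizes area for a $C^{1,\alpha}$ metric, induced by a $C^{1,\alpha}$ embedding in euclidean $\R^4$.
\item[(ii)] $T$ is semicalibrated in the euclidean metric by a $C^{0,\alpha}$ form.
\item[(iii)] $T$ is calibrated by a constant form in a $C^{0,\alpha}$ metric.
\end{itemize}
\end{theorem}

As in \cite{Ch,DSS4}, Theorem \ref{t:main} is proved by induction, separating the sheets of $T$ over branched covers of a disk. We depart from those works in the way the sheets are separated. We approximate $T$ by a multiple valued graph, subtract the exact average of the sheets, and use only competitors with the same average. The average then never has to be differentiated twice. What is left almost minimizes a quadratic energy with log-Lipschitz coefficients, and this is just enough for a Carleman estimate.

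Several ideas are borrowed. The stopping time of Section \ref{s:approx} is a version of the splitting-before-tilting principle of \cite{DS4}. The comparison with homogeneous extensions is that of Weiss \cite{We}, and the Fourier competitor of Section \ref{s:bu} goes back to \cite{Wh,Ch}. Carleman weights adapted to an Osgood modulus appear for instance in \cite{DP}. Carleman estimates for stationary multiple valued maps were obtained in \cite{HS} from first variations.

\section{Preliminaries and the main induction statement}

\subsection{Basic notation and first assumptions}
We work near a point $0\in\spt T\setminus\spt\partial T$, in coordinates where $g(0)$ is euclidean. Masses and norms without subscript are euclidean. Points are written $(x,y)\in\R^2\times\R^n$. We denote balls by $\bB_r(p)$, disks by $B_r(x)$, and set $\bC_r(x)=B_r(x)\times\R^n$ and $\vec\pi_0=e_1\wedge e_2$. For $Q$-valued maps, their metric $\cG$ and their graphs we follow \cite{DS1,DS2}. A \emph{portion} of $T$ is its restriction to a Borel set. Portions inherit the minimality in (a) and the semicalibration in (b).

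The first lemma is related to Bellettini's observation \cite{Be} that semicalibrated $2$-currents are pseudoholomorphic.

\begin{lemma}\label{l:form}
In case (b) there is a Lipschitz form $\tilde\omega$ of $g$-comass at most $1$ such that, for $\|T\|$-a.e. $q$ and every $p$ near $0$,
\[
0\le|\vec T(q)|_{g(p)}-\tilde\omega_p(\vec T(q))\le C|p-q|^2.
\]
\end{lemma}

\begin{proof}
Write $\omega=g(A\,\cdot,\cdot)$ with $A$ skew, so that the comass is the operator norm of $A$. Let $\tilde\omega$ correspond to $\tilde A=2A(1-A^2)^{-1}$. For any scalar product and any $2$-form, $\|\tilde A\|\le1$. If $\|A\|\le1$ and $\omega(f_1,f_2)=1$ for an orthonormal pair, then $Af_1=f_2$ and $Af_2=-f_1$, and the same holds for $\tilde A$. Thus, for $\xi=\vec T(q)$, the quantity $|\xi|_g-\tilde\omega(\xi)$ is a smooth nonnegative function of the pair $(g,\omega)$ which vanishes at $(g(q),\omega_q)$. Taylor's formula concludes the proof.
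\end{proof}

\begin{lemma}\label{l:charts}
For $p$ near $0$ there are charts $\chi_p$ centered at $p$, uniformly $C^{1,1}$ together with their inverses, with the following properties. The pull-back $g_p$ of the euclidean metric by $\chi_p$ equals $g$ at $p$. If $S$ is a portion of $T$ in $\bB_r(p)$ and $Z$ is an integral cycle supported in $\overline\bB_r(p)$, then
\begin{equation}\label{e:quasi}
\mass_{g_p}(S)\le\mass_{g_p}(S+Z)+Cr^2\mass(S).
\end{equation}
Moreover, if a portion $S$ has no boundary in $\bB_r(p)$ and $p\in\spt S$, then
\begin{equation}\label{e:density}
C^{-1}r^2\le\|S\|(\bB_r(p))\le Cr^2.
\end{equation}
\end{lemma}

\begin{proof}
In case (a), a quadratic change of variables makes $G$ euclidean up to second order errors at $\Phi(p)$. Composing with the orthogonal projection on the tangent space of the image of $\Phi$, we get a chart with $|g-g_p|\le Cr^2$ on $\bB_r(p)$, and \eqref{e:quasi} follows. In case (b) take $\chi_p$ affine, and use Lemma \ref{l:form} and the identity $Z(\tilde\omega_p)=0$.

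By \eqref{e:quasi} and comparison with cones, $e^{Cr^2}r^{-2}\|(\chi_p)_\sharp S\|(\bB_r)$ is nondecreasing. This gives \eqref{e:density} for $\|S\|$-a.e. $p$, and hence on the whole support.
\end{proof}

We next reduce to the following situation.

\begin{assumption}\label{a:base}
$T$ has bounded support and no boundary in $\bC_{r_0}$, and it projects on a positive multiple of $\cur{B_{r_0}}$. For some $\alpha\in(0,\frac14]$ and all $r\le r_0$,
\begin{equation}\label{e:decay}
|y|\le C|x|^{1+2\alpha}\ \text{ on }\spt T,\qquad\int_{\bC_r}|\vec T-\vec\pi_0|^2\,d\|T\|\le Cr^{2+4\alpha}.
\end{equation}
\end{assumption}

By K\"all\'en's theorem \cite{Ka}, a Lipschitz metric has locally a $C^{1,1/4}$ isometric embedding $\iota$ in some euclidean space. Project competitors on the tangent spaces of its image and use \eqref{e:quasi} and \eqref{e:density}. This shows that $\iota_\sharp T$ minimizes mass in small balls of radius $r$ up to an error $Cr^{2+1/4}$.

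For such currents \cite[Theorem 3.1]{DSS1} asserts the following. Near a given point the current is a finite sum of currents without boundary, whose supports meet only at that point. Each summand has a multiple of a plane as its unique tangent cone, and in the ball of radius $r$ it lies within $Cr^{1+\gamma_0}$ of that plane, for some $\gamma_0\in(0,\frac14]$.

We pull back by $\iota$ and treat each summand separately. After a rotation, $|y|\le C|x|^{1+\gamma_0}$ on the support. Choose $s\in(r,2r)$ so that the slice of $T$ by $\{|x|=s\}$ has mass at most $Cr$. Compare $T\res\bC_s$ with its projection on $\pi_0$, joined to the slice by vertical segments. By \eqref{e:quasi} the excess integral in \eqref{e:decay} is at most $Cr^{2+\gamma_0}$. So Assumption \ref{a:base} holds with $\alpha=\gamma_0/4$.

\subsection{Packets}
Let $\fB$ be the connected $k$-fold cover of a punctured disk $B_r\setminus\{0\}$, with its flat metric. For $x\in\fB$ we always write $d=|x|$ for the distance from the puncture. Disks $B_\rho(x)\subset\fB$ with $\rho\le d$ are euclidean. We decrease $r$ whenever needed.

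\begin{definition}
Let $\Xi$ be a relatively open and closed subset of $\spt T\cap\bC_r\setminus\{0\}$, with a continuous lift to $\fB$ of the projection $(x,y)\mapsto x$. The lift of $T\res\Xi$ to $\fB\times\R^n$ is a current $S$ without boundary. We call $S$ a \emph{packet of degree $Q\ge1$} if it projects on $Q\cur\fB$.
\end{definition}

A packet is mapped injectively onto a portion of $T$. Hence it satisfies \eqref{e:decay}, and over euclidean disks Lemma \ref{l:charts} applies to it. From now on constants may depend on $T$ and on the packet.

\subsection{The inductive statement}

\begin{theorem}\label{t:induction}
Let $S$ be a packet of degree $Q$. Then, near the puncture,
\begin{itemize}
\item[(A)] either $S$ is $Q$ times the graph of a function $\bar u$ as in Theorem \ref{t:main};
\item[(B)] or $\Xi$ is a finite disjoint union of sets which define packets of degree less than $Q$.
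\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{t:main}}
Under Assumption \ref{a:base}, $T$ itself is a packet with $k=1$. By induction on the degree, near the origin it is a finite sum of disjoint packets as in (A). Each of them is embedded, because packets are mapped homeomorphically onto the corresponding sets $\Xi$.

\section{The approximation and the blow-up theorem}

\subsection{The approximation}
Fix a packet $S$ of degree $Q$. For $x\in\fB$ and $\rho\le d/4$ set
\[
\Theta_x(\rho):=d^{\alpha}\,\frac\rho d\,\log\frac d\rho .
\]
For a $Q$-valued map $u$ we write $\bar u=\frac1Q\sum_iu_i$ and $v=\sum_i\cur{u_i-\bar u}$. A map is \emph{average-free} if the sum of its values vanishes. For a matrix $L$ we write $|Du-L|^2=\sum_i|Du_i-L|^2$.

\begin{theorem}[Approximation]\label{t:approx}
There are $\beta\in(0,\frac14]$, a Lipschitz $Q$-valued map $u$ on $\fB$, a Borel set $K\subset\fB$, a field $\Pi:\fB\to\R^{n\times2}$ and a function $\sigma:\fB\to[0,\infty)$ with the following properties. Define the error measure
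\[
\bmm(A):=\|S\|\big((A\setminus K)\times\R^n\big)+\int_A|Du-\Pi|^3 .
\]
\begin{itemize}
\item[(i)] Over $K$ the current $S$ is the graph of $u$. Moreover $|u(x)|\le Cd^{1+2\alpha}$ and $\int_{B_{d/2}(x)}|Du|^2\le Cd^{2+4\alpha}$.
\item[(ii)] $|\Pi(x)|\le Cd^\alpha$, and $|\Pi(x)-\Pi(x')|\le C\Theta_x(|x-x'|)$ for $|x-x'|\le d/100$.
\item[(iii)] $|v(x)|\le\sigma(x)\le Cd^{1+\alpha/2}$ and $\bmm(\{\sigma=0\})=0$. If $\sigma=\sigma(x)>0$, then
\begin{equation}\label{e:split}
\sigma^4+\Theta_x(\sigma)^{-\beta}\,\bmm(B_{5\sigma}(x))\le C\int_{B_\sigma(x)}\big(|Dv|^2+d^{-2}|v|^2\big).
\end{equation}
\end{itemize}
\end{theorem}

Note that $Q|A\setminus K|\le\bmm(A)$ and $\int_A(|Dv|^3+|D\bar u-\Pi|^3)\le C\bmm(A)$.

\subsection{Conformal coordinates}
For $P\in\R^{n\times2}$ let $\vec P=(e_1,Pe_1)\wedge(e_2,Pe_2)$, and set
\[
F_x(P):=|\vec P|_{g(x,\bar u(x))} .
\]
If the inclusion of a plane is perturbed by a linear map $X$, the second variation of its area element is $|X^\perp|^2+2\det X^\top$. Consequently
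\begin{equation}\label{e:hessian}
D^2F_x(\Pi(x))[\xi,\xi]=\sum_{j,l=1}^2a^{jl}\,(\Gamma\xi e_j)\cdot(\Gamma\xi e_l)+c(\xi).
\end{equation}
Here $a$ and $\Gamma$ are symmetric positive matrices, $\det a=1$, and $c(\xi)$ is a linear combination of the $2\times2$ minors of $\xi$. These coefficients depend smoothly on $g(x,\bar u(x))$ and $\Pi(x)$. Thus $a-I$, $\Gamma-I$ and $c$ satisfy the bounds of Theorem \ref{t:approx}(ii).

In the variable $\zeta=x^{1/k}$ the Beltrami coefficient of $a$ is H\"older continuous and vanishes at $0$. By the Korn--Lichtenstein theorem there is a $C^1$ isothermal coordinate with differential $I$ at $0$. We write it as $e^{(t+i\theta)/k}$, with $\theta\in\bS:=\R/2\pi k\mathbb Z$. In these \emph{cylindrical coordinates} $d$ is comparable to $e^t$, the flat metric is comparable to $e^{2t}(dt^2+d\theta^2)$, and the energy associated with \eqref{e:hessian} has density
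\[
\cQ(Dv):=\sum_i\big(|\Gamma Dv_i|^2+c(Dv_i)\big).
\]
We set $Z_t:=(-\infty,t)\times\bS$ and $\gamma:=\alpha\beta$. Derivatives and integrals on $Z_t$ refer to $dt^2+d\theta^2$. In particular $|v|\le Ce^{(1+2\alpha)t}$ and $|Dv|\le Ce^t$.

By Vitali's lemma there are disjoint disks $B_{\sigma(x_j)}(x_j)$, with $x_j\in Z_t$, whose fivefold enlargements cover $\bmm$-almost all of $Z_t$. So \eqref{e:split} gives
\begin{equation}\label{e:m}
\bmm(Z_t)\le Ce^{\gamma t}\int_{Z_{t+1}}\big(|Dv|^2+|v|^2\big).
\end{equation}
Since $v$ vanishes at the puncture, we also have
\begin{equation}\label{e:rays}
\|v(t,\cdot)\|_{L^2(\bS)}\le\sum_{j\ge0}\|Dv\|_{L^2(Z_{t-j})}.
\end{equation}

\subsection{The dichotomy}
We say that $v$ \emph{vanishes to infinite order} if $\int_{Z_t}|Dv|^2=O(e^{Nt})$ as $t\to-\infty$, for every $N$.

\begin{theorem}[Unique continuation]\label{t:uc}
If $v$ vanishes to infinite order, then $\sigma=0$ near the puncture.
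\end{theorem}

\begin{theorem}[Blow-up]\label{t:bu}
Otherwise there are $\lambda>1$ and a nonzero average-free $Q$-valued map $f_0$ on $\bS$ such that
\[
\lim_{t\to-\infty}\Big(\sup_\theta\cG\big(e^{-\lambda t}v(t,\theta),f_0(\theta)\big)+e^{-2\lambda t}\bmm(Z_t)\Big)=0.
\]
Locally $f_0$ is a sum of smooth sheets, any two of which are identical or disjoint.
\end{theorem}

\subsection{Proof of the inductive step}
If $\sigma=0$ near the puncture, then $v$ and $\bmm$ vanish there. Hence $S$ is $Q$ times the graph of $\bar u$, and $D\bar u=\Pi$. This is alternative (A).

Assume next the conclusion of Theorem \ref{t:bu}. Let $(x,y)\in\spt S$, with $x=(t,\theta)$, have distance $\rho$ from the graph of $u$. The ball of radius $\rho$ around this point carries no mass over $K$. So \eqref{e:density} gives $\rho^2\le C\bmm(Z_{t+1})=o(e^{2\lambda t})$. Since $u$ is Lipschitz, $e^{-\lambda t}(y-\bar u(x))$ lies within $o(1)$ of a value of $f_0(\theta)$. This value is unique and depends continuously on $(x,y)$.

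The set $\{(\theta,z):z\in\spt f_0(\theta)\}$ is a finite union of circles covering $\bS$. We have thus partitioned $\spt S$ into relatively open and closed sets, one for each circle, and lifted each of them to a finite cover of $\fB$. Counting sheets over $K$, we see that the degree of each piece is the multiplicity of its circle in $f_0$. This multiplicity is less than $Q$, because $f_0$ is nonzero and average-free. So (B) holds.

\medskip

The rest of the note is organized as follows.
\begin{itemize}
\item Sections \ref{s:gehring} and \ref{s:approx} prove a higher integrability estimate and deduce Theorem \ref{t:approx}.
\item Section \ref{s:am} shows that $v$ almost minimizes $\int\cQ$.
\item Sections \ref{s:carleman} and \ref{s:bu} prove Theorems \ref{t:uc} and \ref{t:bu}.
\item Section \ref{s:example} contains the example.
\end{itemize}

\section{Higher integrability}\label{s:gehring}

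The next estimate takes the place of the strong approximation theorems of \cite{DS3,DSS2}, which are not stated for our metrics.

\begin{proposition}\label{p:gehring}
There are $\beta\in(0,\frac14]$ and $C$ with the following property. If a portion $S$ has no boundary in $\bB_R(p)$, $p\in\spt S$, and $\vec\pi$ is a unit simple $2$-vector, then
\[
R^{-2}\int_{\bB_{R/2}(p)}|\vec S-\vec\pi|^3\,d\|S\|\le C\Big(R^{-2}\int_{\bB_R(p)}|\vec S-\vec\pi|^2\,d\|S\|+R^2\Big)^{1+\beta}.
\]
\end{proposition}

\subsection{Proof of Proposition \ref{p:gehring}: Step 1}
Set $f=|\vec S-\vec\pi|\le2$, and take averages with respect to $\|S\|$. We claim that, for $\eps\in(0,\frac12)$, $q\in\spt S$ and $\bB_{40r}(q)\subset\bB_R(p)$,
\begin{equation}\label{e:rh}
\fint_{\bB_r(q)}f^2\le C\eps\fint_{\bB_{20r}(q)}f^2+C_\eps\Big(\fint_{\bB_{20r}(q)}f\Big)^2+C_\eps r^2 .
\end{equation}
By \eqref{e:density}, $\|S\|$ is doubling on these balls. For a doubling measure and a sufficiently small $\eps$, Gehring's lemma \cite[Theorem 3.3]{ZG} turns \eqref{e:rh} into a bound for the $L^{2+2\beta}$ average of $f+R$ on interior balls, in terms of its $L^2$ average. Since $f^3\le Cf^{2+2\beta}$, the proposition follows.

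Passing to the chart $\chi_q$ changes $f$ by a bounded factor and an additive term $O(r)$. After rotating and scaling, we may therefore assume that $\vec\pi=\vec\pi_0$, that $S$ has no boundary in $\bB_5$, and that it minimizes the euclidean mass there up to an error $Cr^2$. We must estimate $\int_{\bB_1}f^2$. We may assume that $\eta:=\int_{\bB_4}f$ is small, since otherwise the estimate is trivial.

For small $\eta$ there is $h\in(1,2)$ such that $\spt S$ misses $\{|x|\le2,\ |y|=h\}$. Indeed, along a sequence with $\eta\to0$ the currents subconverge to a locally finite sum of disks parallel to $\pi_0$. The masses converge, because $\frac12f^2=1-\vec S\cdot\vec\pi_0$, and so the supports converge by \eqref{e:density}. Any $h$ which avoids the limiting disks then works for large indices. Let $S_0$ be the restriction of $S$ to $\{|x|<2,\ |y|<h\}$.

\subsection{Proof of Proposition \ref{p:gehring}: Step 2}
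Let $Y$ be the slice of $S_0$ by $\{|x|=s\}$, let $e_\theta$ be the unit angular vector, and set $\phi=|\vec Y-e_\theta|\le Cf$. We choose $s\in(1,2)$ so that $Y$ is an integral cycle with
\[
\mass(Y)\le C,\qquad\int\phi\,d\|Y\|\le C\eta,\qquad\int\phi^2\,d\|Y\|\le C\int_{\bB_4}f^2 .
\]
By \cite[4.2.25]{Fe}, $Y$ is a sum without cancellation of closed curves $(x(\ell),y(\ell))$, parametrized by arc length. On each of them $|y-y(0)|\le C\eta$, and the winding number of $x$ is nonnegative because $\eta$ is small. We fill the curve with the annulus
\[
(\ell,t)\mapsto\big((1-\eps t)x(\ell),\ y(0)+(1-t)(y(\ell)-y(0))\big),\qquad t\in[0,1],
\]
and with a horizontal disk, whose multiplicity is the winding number. The Jacobian $2$-vector of the annulus is $J=A\vec\pi_0+b$, where $A=\eps s(1-\eps t)\ge\eps/2$ and $|b|\le C(\eps\phi+\eta)$. Hence
\[
|J|-J\cdot\vec\pi_0\le4|b|^2/A\le C(\eps\phi^2+\eta^2/\eps).
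\]
The sum $S'$ of these fillings has the same boundary as $S_0\res\bC_s$, so the two currents agree on the form $dx_1\wedge dx_2$. Therefore
\[
\frac12\int_{\bB_1}f^2\le\mass(S')-S'(dx_1\wedge dx_2)+Cr^2\le C\eps\int_{\bB_4}f^2+\frac C\eps\eta^2+Cr^2,
\]
which is \eqref{e:rh}.

\section{The stopping radius and proof of Theorem \ref{t:approx}}\label{s:approx}

In this section we use the flat coordinates of $\fB$, and $d$ is small.

\subsection{Step 1: the map $u$}
Let
\[
\be(A):=\|S\|(A\times\R^n)-Q|A|=\frac12\int_{A\times\R^n}|\vec S-\vec\pi_0|^2\,d\|S\|.
\]
Call $B_s(x)$, with $s\le d/2$, a \emph{bad disk} if $\be(B_s(x))>s^2/10$. Let $K$ be the set of points which are not centers of bad disks.

We use \cite[Proposition 2.2]{DS3}, which requires no minimality. In a cylinder $\bC_{4s}$ of small excess, over the points of $B_{3s}$ where the maximal function of $\be$ is less than $\frac12$, the current is the graph of a $Q$-valued map with Lipschitz constant at most $C$. Together with \eqref{e:decay}, this shows that over $K$ the packet is the graph of one Lipschitz map. We extend it to $\fB$ with Almgren's bi-Lipschitz embedding and Lipschitz retraction \cite[Theorem 2.1]{DS1}.

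By \eqref{e:decay}, bad disks have radius at most $Cd^{1+2\alpha}$. Besicovitch's covering theorem gives $|B_{d/2}(x)\setminus K|\le Cd^{2+4\alpha}$. In particular $\operatorname{dist}(x,K)\le Cd^{1+2\alpha}$, and (i) follows.

\subsection{Step 2: the radius $\sigma$ and the field $\Pi$}
Set
\[
\bE(x,\rho):=\min_{\vec\pi}\ \rho^{-2}\int_{\bC_\rho(x)}|\vec S-\vec\pi|^2\,d\|S\|.
\]
Let $\sigma(x)$ be the least $s\ge|v(x)|$ such that $\bE(x,\rho)\le\Theta_x(\rho)^2$ for all $\rho\in(s,d/4]$. Since $\bE(x,\rho)\le Cd^{4\alpha}(d/\rho)^2$, we have $\sigma(x)\le Cd^{1+\alpha/2}$. As $\rho^2\bE(x,\rho)$ is nondecreasing,
\begin{equation}\label{e:stop}
\bE(x,\sigma(x))=\Theta_x(\sigma(x))^2\qquad\text{if }\sigma(x)>|v(x)|.
\end{equation}

Let $\sigma(x)\le\rho\le d/4$. Since $\|S\|(\bC_\rho(x))\ge Q\pi\rho^2$, optimal planes for overlapping disks of comparable radii differ by at most $C\Theta_x(\rho)$. Moreover $\sum_{j\ge0}\Theta_x(2^{-j}\rho)\le C\Theta_x(\rho)$. So these planes are graphs of matrices $L(x,\rho)$ with $|L(x,\rho)|\le Cd^\alpha$, and consequently
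\begin{equation}\label{e:small}
\be(B_\rho(x))\le Cd^{2\alpha}\rho^2\qquad\text{for }\sigma(x)\le\rho\le d/4 .
\end{equation}
Put $L(x)=L(x,\sigma(x))$, understood as a limit if $\sigma(x)=0$. Then $|L(x)-L(x,\rho)|\le C\Theta_x(\rho)$. For $x,x'$ in a disk $B=B_{|x_0|/40}(x_0)$, with the concave modulus $\vartheta=\Theta_{x_0}$,
\[
|L(x)-L(x')|\le C_0\big(\vartheta(|x-x'|)+\vartheta(\sigma(x))+\vartheta(\sigma(x'))\big).
\]
On $B$ define, entry by entry,
\[
\Pi_B(x):=\inf_{x'\in B}\big\{L(x')+C_0\vartheta(\sigma(x'))+C_0\vartheta(|x-x'|)\big\}.
\]
This field has modulus $C\vartheta$, and $|\Pi_B(x)-L(x)|\le C\vartheta(\sigma(x))$. Gluing with a Whitney partition of unity we obtain a field $\Pi$ which satisfies (ii) and $|\Pi(x)-L(x,\rho)|\le C\Theta_x(\rho)$ for $\rho\ge\sigma(x)$.

\subsection{Step 3: estimates above the stopping radius}
Fix $x$ and $\rho>0$ with $\sigma(x)\le\rho\le d/100$. Write $B_\rho=B_\rho(x)$, $L=\Pi(x)$, $\Theta=\Theta_x(\rho)$ and $p=(x,\bar u(x))$. Note that $\rho\le d^{1-\alpha}\Theta$. We claim that
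\begin{gather}
\int_{B_\rho}|Du-L|^2\le C\Theta^2\rho^2,\qquad\bmm(B_\rho)+\int_{B_\rho}|Du-L|^3\le C\Theta^{2+2\beta}\rho^2,\label{e:above}\\
\spt S\cap\bC_\rho(x)\subset\bB_{C\rho}(p).\label{e:height}
\end{gather}
Let $\vec\pi$ orient the graph of $L$. By Step 2, $\int_{\bC_{3\rho}(x)}|\vec S-\vec\pi|^2\le C\Theta^2\rho^2$. By \eqref{e:density} and \eqref{e:small}, the support of $S$ in $\bC_{2\rho}(x)$ is covered by a bounded number of balls of radius $\rho/2$ centered on it. Proposition \ref{p:gehring} gives
\[
\int_{\bC_{2\rho}(x)}|\vec S-\vec\pi|^3\,d\|S\|\le C\Theta^{2+2\beta}\rho^2 .
\]
A bad disk $B_s(x')$ with $x'\in B_\rho$ has $s<\rho$, for otherwise it would contradict \eqref{e:small} in $B_{2s}(x)$. Over it, $\|S\|(\bC_s(x'))\le C\be(B_s(x'))$. Since $|\vec\pi-\vec\pi_0|\le Cd^\alpha$, Young's inequality yields
\[
\|S\|(\bC_s(x'))\le C\int_{\bC_s(x')}|\vec S-\vec\pi|^3\,d\|S\|.
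\]
By Besicovitch's theorem, the mass of $S$ over $B_\rho\setminus K$ is at most $C\Theta^{2+2\beta}\rho^2$. Over $K$ we have $|Du_i-L|\le C|\vec S-\vec\pi|$, and on $B_\rho$ we have $|\Pi-L|\le C\Theta$. This proves \eqref{e:above}.

By \eqref{e:density} and the same mass bound over $B_{2\rho}\setminus K$, every point of $\spt S\cap\bC_\rho(x)$ lies within $\rho$ of the graph of $u$. Since $|v(x)|\le\rho$ and $u$ is Lipschitz, \eqref{e:height} follows. Finally, at points with $\sigma(x)=0$ we have $\bmm(B_\rho(x))=o(\rho^2)$. Hence $\bmm(\{\sigma=0\})=0$.

\subsection{Step 4: the average is almost harmonic}
Keep the notation of Step 3. Let $\psi$ be Lipschitz and vanish outside $B_\rho$, with $|D\psi|\le C$. Deform $S$ by the maps $(x',y)\mapsto(x',y\pm\psi(x'))$. By \eqref{e:quasi} and \eqref{e:height}, the $g_p$-mass decreases by at most $C\rho^4$. Since $g_p$ is Lipschitz and $g_p(p)=g(p)$, the change of mass equals
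\[
\pm\int\sum_iDF_x(Du_i):D\psi+O\Big(\int\big(|\psi|+\rho|D\psi|+|D\psi|^2\big)+\bmm(B_\rho)\|D\psi\|_\infty\Big).
\]
Expand $DF_x$ at $L$ and use \eqref{e:hessian}, with the coefficients frozen at $x$. The constant term and the minors integrate to zero. Replacing $\psi$ by $\Gamma^{-2}\psi$ we find
\begin{equation}\label{e:harm}
\Big|\int\sum_{j,l}a^{jl}\partial_j\bar u\cdot\partial_l\psi\Big|\le C\rho^4+C\int\big(|D\psi|^2+|Du-L|^2|D\psi|\big)+C\bmm(B_\rho)\|D\psi\|_\infty .
\end{equation}
Normalize $\|D\psi\|_\infty=\rho$, and use \eqref{e:above} and $\rho+\Theta^2\le Cd^{2\alpha-1}\rho$. By homogeneity, the left hand side of \eqref{e:harm} is at most $Cd^{2\alpha-1}\rho^3\|D\psi\|_\infty$ for every $\psi$.

Let $h_\rho$ solve $\operatorname{div}(aDh_\rho)=0$ in $B_\rho$, with boundary values $\bar u$. The solution of $\operatorname{div}(aD\psi)=\xi$ with zero boundary values satisfies $\|D\psi\|_\infty\le C\rho\|\xi\|_\infty$. So, by duality,
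\[
\fint_{B_\rho}|\bar u-h_\rho|\le Cd^{2\alpha-1}\rho^2 .
\]
Interior estimates give $|D^2(h_\rho-h_{2\rho})|\le Cd^{2\alpha-1}$ on $B_{\rho/2}$. When $\rho$ is comparable to $d$, the same bound holds for $D^2h_\rho$, by (i).

Assume now that $\sigma=\sigma(x)>0$, and from here on write $\Theta=\Theta_x(\sigma)$. Summing over dyadic scales, $|D^2h_{4\sigma}|\le Cd^{2\alpha-1}\log(d/\sigma)$ on $B_{2\sigma}$. Hence there is an affine map $\ell$ such that $\phi:=\bar u-\ell$ satisfies
\begin{equation}\label{e:affine}
\fint_{B_{2\sigma}}|\phi|\le Cd^\alpha\sigma\Theta .
\end{equation}

\subsection{Step 5: splitting}
By \eqref{e:above}, \eqref{e:affine} and the Poincar\'e inequality, $|D\ell-L|\le C\Theta$. Thus $\fint_{B_{2\sigma}}|D\phi|^2\le C\Theta^2$. The planar inequality $\|\phi\|_{L^2}^2\le C\|\phi\|_{L^1}\|\phi\|_{W^{1,2}}$, rescaled, gives $\fint_{B_{2\sigma}}|\phi|^2\le Cd^\alpha\sigma^2\Theta^2$.

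Test \eqref{e:harm} with $\psi=\eps\chi^2\phi$, where $\chi$ is a cut-off between $B_\sigma$ and $B_{2\sigma}$ and $\eps$ is a small fixed constant. Use $|Du-L|^2|D\psi|\le C|Du-L|^3+|D\psi|^2$, and absorb the term $C\eps^2\int\chi^2|D\phi|^2$. We obtain
\[
\int_{B_\sigma}|D\phi|^2\le C\big(d^\alpha+\Theta^{2\beta}\big)\Theta^2\sigma^2 .
\]
If $\sigma>|v(x)|$, we compare in \eqref{e:stop} with the graph of $D\ell$:
\[
\Theta^2\sigma^2\le C\int_{B_\sigma}\big(|Dv|^2+|D\phi|^2\big)+C\bmm(B_\sigma).
\]
For small $d$ the last two terms can be absorbed, and $\int_{B_\sigma}|Dv|^2\ge C^{-1}\Theta^2\sigma^2$. If instead $\sigma=|v(x)|$, then $\int_{B_\sigma}|v|^2\ge C^{-1}\sigma^4$, because $v$ is Lipschitz.

We have $\sigma\le\Theta$ and $\Theta^{2+\beta}\le C(\sigma/d)^2$. So in both cases the integral in \eqref{e:split} is at least $C^{-1}(\sigma^4+\Theta^{2+\beta}\sigma^2)$. Estimate \eqref{e:above} with $\rho=5\sigma$ completes the proof of Theorem \ref{t:approx}.

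\section{Almost minimizing property}\label{s:am}

\begin{definition}
A \emph{$\Lambda$-competitor} on $Z_t$ is an average-free Lipschitz $Q$-valued map $v'$ which equals $v$ on $\{t\}\times\bS$ and satisfies $|v'|+|Dv'|\le\Lambda e^s$ at a.e. point $(s,\theta)$.
\end{definition}

\begin{proposition}\label{p:am}
For every $\Lambda$ there is $C$ such that, for all sufficiently negative $t$ and all $\Lambda$-competitors $v'$ on $Z_t$,
\[
\int_{Z_t}\cQ(Dv)\le\int_{Z_t}\cQ(Dv')+C\int_{Z_t}\big(\mathcal R(v)+\mathcal R(v')+e^{-s}|Dv'|^3\big)+C\bmm(Z_t),
\]
where $\mathcal R(v):=e^s|v|(|v|+|Dv|)$.
\end{proposition}

The graphs of $v$ and $v'$ have the same boundary \cite{DS2}, and both maps decay at the puncture. Apply Stokes' theorem to forms $b\,y_j\,dy_l$. For every combination $c'$ of minors with bounded Lipschitz coefficients, we get
\begin{equation}\label{e:null}
\Big|\int_{Z_t}\sum_i\big(c'(Dv_i)-c'(Dv_i')\big)\Big|\le C\int_{Z_t}|Dc'|\big(|v||Dv|+|v'||Dv'|\big).
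\end{equation}

To prove the proposition we return to the flat coordinates. Let $\Omega\subset\fB$ correspond to $Z_t$, and set $u_i'=\bar u+v_i'$. The flat derivatives of $u'$ are bounded by a constant depending on $\Lambda$. Put
\begin{gather*}
\mathcal I(v):=\frac12\int_\Omega\sum_iD^2F_x(\Pi)[Dv_i,Dv_i],\\
\Err:=\int_\Omega\big(|v|^2+|v||Dv|+|v'|^2+|v'||Dv'|+|Dv'|^3\big)+\bmm(\Omega).
\end{gather*}
We must show that $\mathcal I(v)\le\mathcal I(v')+C\,\Err$.

\subsection{Proof of Proposition \ref{p:am} in case (a)}
We may assume that $\Phi$ is an embedding, with image $\Sigma$. Let $\nu_j$ be a Lipschitz orthonormal frame of its $G$-normal bundle. The map $(q,s)\mapsto\Phi(q)+\sum s_j\nu_j(q)$ is locally bi-Lipschitz, and its differential is $(D\Phi,\nu)+O(|s|)$. Hence there is a retraction on $\Sigma$ with local Lipschitz constant at most $1+C\operatorname{dist}(\cdot,\Sigma)$ for the metric $G$. So $\hat T=\Phi_\sharp T$ satisfies, for every integral cycle $Z$ near $\Phi(0)$,
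\begin{equation}\label{e:penal}
\mass_G(\hat T)\le\int\big(1+C\operatorname{dist}(\cdot,\Sigma)\big)\,d\|\hat T+Z\|_G .
\end{equation}

Write $W_i=\Phi(x,u_i)=\bar W+V_i$ with $V$ average-free. Let $V'$ be the average-free part of $\sum_i\cur{\Phi(x,u'_i)}$, and set $W_i'=\bar W+V_i'$. Since $\Phi\in C^{1,1}$ and $v,v'$ are average-free, the averages of $\Phi(x,u_i)$ and of $\Phi(x,u_i')$ equal $\Phi(x,\bar u)$ up to $O(|v|^2)$ and $O(|v'|^2)$ respectively. Therefore
\[
\operatorname{dist}(W_i',\Sigma)\le C(|v|^2+|v'|^2).
\]
Let $\cF(q,P)=|Pe_1\wedge Pe_2|_{G(q)}$. Apply \eqref{e:penal} to the cycle $Z=W'_\sharp\cur\Omega-W_\sharp\cur\Omega$. The current $W_\sharp\cur\Omega$ lies in $\Sigma$, and it differs from the corresponding portion of $\hat T$ by a mass at most $C\bmm(\Omega)$. We conclude that
\begin{equation}\label{e:areas}
\int_\Omega\sum_i\cF(W_i,DW_i)\le\int_\Omega\sum_i\cF(W_i',DW_i')+C\,\Err .
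\end{equation}

Expand both sides at $(\bar W,D\bar W)$. The linear terms vanish identically, since $V$ and $V'$ are average-free. As $G\in C^{1,1}$,
\begin{align*}
\sum_i\cF(W_i',DW_i')={}&Q\cF(\bar W,D\bar W)+\frac12\sum_i\cF_{PP}(\bar W,D\bar W)[DV_i',DV_i']\\
&+O\big(|V'|^2+|V'||DV'|+|DV'|^3\big).
\end{align*}
Moreover $|V'|\le C|v'|$, and
\[
DV_i'=D\Phi(x,\bar u)(0,Dv_i')+O(|v'|),\qquad D\bar W=D\Phi(x,\bar u)(I,\Pi)+O(|v|+|D\bar u-\Pi|).
\]
Finally $F_x(P)=\cF\big(\Phi(x,\bar u),D\Phi(x,\bar u)(I,P)\big)$. By Young's inequality, the integral on the right of \eqref{e:areas} is thus $Q\int_\Omega\cF(\bar W,D\bar W)+\mathcal I(v')+O(\Err)$. The same computation applies to $v$, and the claim follows.

\subsection{Proof of Proposition \ref{p:am} in case (b)}
Let $\Omega_x(P):=\tilde\omega_{(x,\bar u(x))}(\vec P)$. By Lemma \ref{l:form},
\[
F_x(Du_i)\le\Omega_x(Du_i)+C|v|^2\ \text{ a.e. on }K,\qquad\Omega_x(Du_i')\le F_x(Du_i')\ \text{ a.e. on }\Omega.
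\]
The function $\Omega_x$ is the sum of an affine function and a combination $c'$ of minors, with coefficients Lipschitz in $x$. Since $u$ and $u'$ have the same average,
\[
\sum_i\big(\Omega_x(Du_i)-\Omega_x(Du_i')\big)=\sum_i\big(c'(Dv_i)-c'(Dv_i')\big).
\]
By \eqref{e:null}, $\int_\Omega\sum_iF_x(Du_i)\le\int_\Omega\sum_iF_x(Du_i')+C\,\Err$. A Taylor expansion at $D\bar u$, in which the linear terms again vanish, gives the claim.

\section{The Carleman estimate and proof of Theorem \ref{t:uc}}\label{s:carleman}

We work in cylindrical coordinates and assume that $v$ vanishes to infinite order.

\begin{proposition}\label{p:improve}
There are $\delta_0>0$ and $\bar t<0$ with the following property. Let $\delta\le\delta_0$ and $\frac9\alpha\log\delta\le t_0\le\bar t$. If
\begin{equation}\label{e:hyp}
\sigma\le\delta e^{(1+\gamma)t}\qquad\text{on }Z_{t_0},
\end{equation}
then $\sigma\le\frac\delta2e^{(1+\gamma)t}$ on $Z_{t_0-2\delta^{\beta/8}}$.
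\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:uc}]
Since $\gamma\le\alpha/4$, Theorem \ref{t:approx}(iii) gives \eqref{e:hyp} with $\delta=e^{\alpha t_0/8}$, for all sufficiently negative $t_0$. We may also assume that $2\sum_{j\ge0}(2^{-j}\delta)^{\beta/8}\le1$. The proposition can then be applied indefinitely, and $\sigma=0$ on $Z_{t_0-1}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:improve}: Step 1}
Set
\[
\tau:=\delta^{-\beta/2},\qquad\kappa(t):=e^{\gamma t}\log\tau,
\]
so that $\tau^2\delta\le1$ and $\kappa\le\sqrt\tau$. Let $\Gamma_\tau$ and $c_\tau$ be mollifications of $\Gamma$ and $c$ at scale $1/\tau$. By the log-Lipschitz bounds,
\[
|\Gamma-\Gamma_\tau|+|c-c_\tau|\le C\kappa/\tau,\qquad|D\Gamma_\tau|+|Dc_\tau|\le C\kappa .
\]
Put $f=\Gamma_\tau v$ and, for a competitor, $f'=\Gamma_\tau v'$. In Proposition \ref{p:am} replace $\sum_i|\Gamma Dv_i|^2$ by $|Df|^2$ and $c$ by $c_\tau$, and then remove $c_\tau$ using \eqref{e:null}. The errors made, and also $\mathcal R(v)$, are pointwise bounded by a constant times
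\[
\mathcal R_\mu(f):=\kappa\big(\mu^{-1}|Df|^2+\mu|f|^2\big),\qquad\text{for any }\mu\in[\sqrt\tau,\tau].
\]
The same holds for $v'$ and $f'$. We also note that
\begin{equation}\label{e:control}
\tau^{-1}e^{\gamma t}\big(|Dv|^2+|v|^2\big)\le C\mathcal R_\mu(f).
\end{equation}

For a constant $M\ge1$ to be chosen, define the weights
\[
\lambda(t):=\tau^{1-2Me^{\gamma t}/\gamma},\qquad\varrho(t):=\exp\int_t^{t_0}(2\lambda-M\kappa).
\]
We require $4Me^{\gamma\bar t}\le\gamma$. Then, for $t\le t_0$,
\[
\sqrt\tau\le\lambda\le\tau,\qquad\lambda'=-2M\kappa\lambda,\qquad M\kappa\le\lambda,\qquad\lambda\varrho\le-\varrho'\le2\lambda\varrho .
\]
In Steps 1 to 3 the constants $C$ do not depend on $M$, $\delta$ or $t_0$. Define
\[
\bD(t)=\int_{Z_t}|Df|^2,\qquad\bH(t)=\int_\bS|f(t,\cdot)|^2,\qquad\bA(t)=\int_\bS|\partial_\theta f(t,\cdot)|^2 .
\]

Fix $t\le t_0$, and take $f'(s,\theta)=e^{\lambda(t)(s-t)}f(t,\theta)$. The map $v'=\Gamma_\tau^{-1}f'$ satisfies
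\[
|v'|+|Dv'|\le Ce^{\lambda(t)(s-t)}\big(|\partial_\theta v|+\lambda|v|\big)(t,\theta).
\]
Since $\lambda|v|\le\tau\sigma\le e^t$, it is a $C$-competitor. Use $\mathcal R_{\lambda(s)}$ for $f$ and $\mathcal R_{\lambda(t)}$ for $f'$. For a.e. $t$ we obtain
\begin{equation}\label{e:compare}
\bD\le\frac{\bA+\lambda^2\bH}{2\lambda}+\cE,
\end{equation}
where
\[
\cE(t):=C\int_{Z_t}\mathcal R_\lambda(f)+C\bmm(Z_t)+\frac C\lambda\int_{\{t\}\times\bS}\Big(\mathcal R_\lambda(f)+e^{-t}\big(|Dv|^3+\lambda^3|v|^3\big)\Big).
\]

\subsection{Proof of Proposition \ref{p:improve}: Step 2}
Set $\bW=\bD-\lambda\bH$. From $\int_\bS|\partial_tf-\lambda f|^2\ge0$ and \eqref{e:compare},
\[
\bW'\ge\bA-\lambda^2\bH-\lambda'\bH\ge2\lambda\bW+2M\kappa\lambda\bH-2\lambda\cE .
\]
Therefore
\[
(\varrho\bW)'\ge M\varrho\kappa(\bD+\lambda\bH)-2\lambda\varrho\,\cE .
\]
By \eqref{e:rays} and the infinite order of vanishing, all the weighted integrals below are finite and there are no boundary terms at $-\infty$. Integrating over $(-\infty,t_0)$,
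\[
M\int\varrho\kappa(\bD+\lambda\bH)\,dt\le\bD(t_0)+2\int\lambda\varrho\,\cE\,dt .
\]
Let $J:=\int_{Z_{t_0}}\varrho\,\mathcal R_\lambda(f)$. The function $\kappa/\lambda$ is increasing and at most $1$. So an integration by parts gives $\int\varrho\kappa\lambda^{-1}\bD'\le\bD(t_0)+2\int\varrho\kappa\bD$. By \eqref{e:hyp}, $\bD(t_0)\le C$. Altogether
\begin{equation}\label{e:J}
MJ\le CM+4\int_{-\infty}^{t_0}\lambda\varrho\,\cE\,dt .
\end{equation}

\subsection{Proof of Proposition \ref{p:improve}: Step 3}
We have $\int_s^{t_0}\lambda\varrho\,dt\le\varrho(s)$, and $e^{-t}|Dv|^3\,dt\,d\theta\le C\bmm$ as measures. By \eqref{e:hyp}, $e^{-t}\lambda^2|v|\le\tau^2\delta e^{\gamma t}\le\kappa$. Hence Fubini's theorem gives
\[
\int_{-\infty}^{t_0}\lambda\varrho\,\cE\,dt\le CJ+C\int_{Z_{t_0}}\varrho\,d\bmm .
\]
Extend $\varrho$ by $1$ for $t>t_0$, and use the covering of $Z_{t_0}$ which led to \eqref{e:m}. By \eqref{e:hyp} the disks have cylindrical size at most $C\delta$. So $\log\varrho$ oscillates by at most $C\tau\delta\le C$ on their enlargements. Moreover $\Theta_x(\sigma)^\beta\le C(e^{\alpha t}\sqrt\delta)^\beta=Ce^{\gamma t}/\tau$. From \eqref{e:split} and \eqref{e:control},
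\[
\int_{Z_{t_0}}\varrho\,d\bmm\le C\int_{Z_{t_0+1}}\varrho\,\tau^{-1}e^{\gamma t}\big(|Dv|^2+|v|^2\big)\le CJ+C .
\]
Thus \eqref{e:J} becomes $MJ\le CM+CJ$. We fix $M=2C$, and then $\bar t$. This gives $J\le C$. Since $\varrho\ge e^{\sqrt\tau(t_0-t)}$, we have proved the Carleman estimate
\begin{equation}\label{e:carleman}
\int_{Z_{t_0}}e^{\sqrt\tau(t_0-t)+\gamma t}\big(|Dv|^2+|v|^2\big)\le C\tau .
\end{equation}

\subsection{Proof of Proposition \ref{p:improve}: Step 4}
Let $x=(t,\theta)$ with $t_0-t\ge2\tau^{-1/4}=2\delta^{\beta/8}$. The disk $B_{\sigma(x)}(x)$ lies at distance at least $(t_0-t)/2$ from $\{t_0\}\times\bS$. By \eqref{e:split} and \eqref{e:carleman},
\[
\sigma(x)^4\le C\tau\,e^{-\gamma t}e^{-\sqrt\tau(t_0-t)/2}.
\]
This is at most $(\delta/2)^4e^{4(1+\gamma)t}$ provided
\[
C\tau\delta^{-4}e^{9|t_0|}\le e^{(\sqrt\tau/2-9)(t_0-t)} .
\]
The left hand side is bounded by a fixed power of $1/\delta$, while the right hand side is at least $\exp(\delta^{-\beta/8}/2)$. So the inequality holds if $\delta_0$ is small.

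\section{Blow-up and proof of Theorem \ref{t:bu}}\label{s:bu}

Now let $\bD$, $\bH$ and $\bA$ be defined with $v$ in place of $f$, and set
\[
\lambda:=\sup\{\mu:\bD(t)=O(e^{2\mu t})\text{ as }t\to-\infty\}.
\]
By assumption $\lambda<\infty$, and by Theorem \ref{t:approx}(i) $\lambda>1$. From \eqref{e:rays} and \eqref{e:m},
\begin{equation}\label{e:apriori}
\bD+\bH=O(e^{2\mu t})\quad\text{for all }\mu<\lambda,\qquad\bmm(Z_t)=O(e^{(2\lambda+\gamma/2)t}).
\end{equation}
Since $|\cQ(\xi)-|\xi|^2|\le Ce^{\alpha t}|\xi|^2$, Proposition \ref{p:am} gives, for every $\Lambda$-competitor $v'$,
\begin{equation}\label{e:dir}
\bD(t)\le\int_{Z_t}|Dv'|^2+C\int_{Z_t}\Big(e^{\alpha s}\big(|v'|^2+|Dv'|^2\big)+e^{-s}|Dv'|^3\Big)+Ce^{(2\lambda+\gamma/2)t}.
\end{equation}

\subsection{Step 1: uniqueness of the limit $f_0$}
Fix $t$. By \cite[Proposition 1.2]{DS1}, $v(t,\cdot)$ has a Lipschitz selection $v_1,\dots,v_Q$ on $\R$, and we may choose it so that translation by $2\pi k$ permutes the $v_i$. Their Fourier frequencies $\nu\ge0$ then lie in the discrete set $(kQ!)^{-1}\mathbb Z$. Choose $\eps\in(0,\lambda-1)$ so that this set misses $[\lambda-\eps,\lambda+\eps]\setminus\{\lambda\}$.

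Split $v_i=v_i^-+v_i^0+v_i^+$ according to whether $\nu<\lambda$, $\nu=\lambda$ or $\nu>\lambda$. Set
\[
v_i'(s,\theta):=e^{(\lambda-\eps)(s-t)}v_i^-(\theta)+e^{\lambda(s-t)}v_i^0(\theta)+e^{(\lambda+\eps)(s-t)}v_i^+(\theta).
\]
The splitting is linear and commutes with translations, so $v'$ is well defined on $Z_t$ and average-free. Only finitely many frequencies are at most $\lambda$. Hence
\[
|v'|+|Dv'|\le Ce^{(\lambda-\eps)(s-t)}\big(|\partial_\theta v|+|v|+\sqrt\bH\big)(t,\theta),
\]
and $v'$ is a $C$-competitor.

A mode of frequency $\nu$ and unit $L^2$ norm, extended with exponent $\mu$, has energy $(\nu^2+\mu^2)/(2\mu)$. With our choice of $\mu$ for each $\nu$,
\[
\frac{\nu^2+\lambda^2}{2\lambda}-\frac{\nu^2+\mu^2}{2\mu}=\frac{(\mu-\lambda)(\nu^2-\lambda\mu)}{2\lambda\mu}\ge C^{-1}|\nu^2-\lambda^2| .
\]
Put $\bW=\bD-\lambda\bH$, $Y=\bA-\lambda^2\bH$ and $\bN=\int_\bS|\partial_tv-\lambda v|^2$. Then $\bW'=Y+\bN$, and \eqref{e:dir} gives
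\[
2\lambda\bW\le Y-C^{-1}|Y|+\cE,\qquad\cE:=Ce^{\alpha t}(\bA+\bH)+Ce^{-t}\int_\bS|Dv|^3+Ce^{(2\lambda+\gamma/2)t}.
\]
By \eqref{e:apriori}, $\int_{t-1}^t\cE\le Ce^{(2\lambda+\gamma/2)t}$.

For a small $b\in(0,\gamma/2)$ we deduce $(2\lambda\pm b)\bW\le Y+2\cE$, that is,
\[
\big(e^{-(2\lambda\pm b)t}\bW\big)'\ge e^{-(2\lambda\pm b)t}(\bN-2\cE).
\]
Integrate the inequality with the minus sign from $-\infty$, using \eqref{e:apriori}. This gives $\bW\ge-Ce^{(2\lambda+\gamma/2)t}$. Then integrate the one with the plus sign from $t$ to a fixed time. We conclude that
\[
|\bW(t)|+\int_{t-1}^t\bN\le Ce^{(2\lambda+b)t}.
\]
Thus $\tilde v:=e^{-\lambda t}v$ converges to an average-free map $f_0$, with
\begin{equation}\label{e:rate}
\int_{t-1}^t\int_\bS|\partial_t\tilde v|^2+\int_\bS\cG(\tilde v(t,\cdot),f_0)^2\le Ce^{bt}.
\end{equation}
In particular $\bD=\bW+\lambda\bH\le Ce^{2\lambda t}$. If $f_0$ were zero, we would have $\bD\le Ce^{(2\lambda+b)t}$, against the definition of $\lambda$.

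\subsection{Step 2: minimality of the limit}
Let $t_j\to-\infty$. The maps $v_j(t,\theta)=e^{-\lambda t_j}v(t_j+t,\theta)$ have bounded energy on $Z_0$ and converge locally in $L^2$ to $v_\infty=e^{\lambda t}f_0(\theta)$. In the variable $\zeta=e^{(t+i\theta)/k}$, the limit is a homogeneous $W^{1,2}$ map on the unit disk. We claim that it minimizes the Dirichlet energy.

If not, by homogeneity some map which equals $v_\infty$ for $t\ge-1$ has energy smaller by $2\eta>0$. Approximate it with Lipschitz maps \cite[Lemma 3.5]{DS3}, subtract the average, and multiply by a logarithmic cut-off at $\zeta=0$. For every $h=1/N$, with $N$ a positive integer, we find an average-free Lipschitz map $\phi$, vanishing near $\zeta=0$, with
\[
\int_{Z_a}|D\phi|^2\le\int_{Z_a}|Dv_\infty|^2-\eta\quad\text{for all }a\in[-1,0],\qquad\int_{Z_0\setminus Z_{-1}}\cG(\phi,v_\infty)^2\le h^3 .
\]
Along a subsequence, some layer $[a,a+h]\times\bS\subset[-1,0]\times\bS$ carries at most $Ch$ of the energies of $v_j$ and $\phi$. In this layer we interpolate from $\phi$ to $v_j$, using Almgren's embedding and retraction, and subtract the average. The interpolation has derivative at most
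\[
C\big(|Dv_j|+|D\phi|+h^{-1}\cG(v_j,\phi)\big).
\]
Extend it by $\phi$ on $Z_a$ and scale back. For large $j$ we obtain a $C$-competitor on $Z_{t_j+a+h}$.

All error terms in \eqref{e:dir} are $o(e^{2\lambda t_j})$. For the cubic one this follows from $\lambda>1$, from $|v|\le Ce^{(1+2\alpha)t}$ and from the bound on $\bmm$ in \eqref{e:apriori}. By lower semicontinuity,
\[
\int_{Z_a}|Dv_\infty|^2\le\int_{Z_a}|D\phi|^2+Ch,
\]
which is false for small $h$. The claim is proved.

By \cite[Theorem 0.12]{DS1}, a Dir-minimizing map on a planar domain is, away from isolated points, locally a sum of harmonic sheets which are identical or disjoint. By homogeneity the only possible exceptional point of $v_\infty$ is $\zeta=0$. So $f_0$ has the structure stated in Theorem \ref{t:bu}.

\subsection{Step 3: uniform convergence}
We use a logarithmic interpolation, as in the blow-up analysis of \cite{DSS4}. On the strip $[t-2,t]\times\bS$ consider the real function $\phi=\cG(\tilde v,f_0)$, and put $\eta=e^{bt/2}$. By \eqref{e:rate} and Steps 1 and 2,
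\[
\|\phi\|_{L^2}+\|\partial_t\phi\|_{L^2}\le C\eta,\qquad\|\partial_\theta\phi\|_{L^2}\le C,\qquad\operatorname{Lip}(\phi)\le Ce^{-\lambda t}.
\]
After the substitution $\theta=\eta\theta'$ we have $\|\phi\|_{W^{1,2}}\le C\sqrt\eta$. Take concentric disks of radii $2^{-j}$ around a point of the middle circle. The first average of $\phi$, and the difference of any two consecutive averages, are at most $C\sqrt\eta$. After $C|t|$ steps the Lipschitz bound shows that the average is within $\sqrt\eta$ of the value at the center. Thus $\phi\le C|t|\sqrt\eta$ on the middle circle, and this tends to $0$. Together with \eqref{e:apriori}, this proves Theorem \ref{t:bu}.

\section{Proof of Theorem \ref{t:sharp}}\label{s:example}

The example is a cylinder over a pair of branching geodesics, a phenomenon which goes back to Hartman \cite{Ha}. Use coordinates $(x,y,z)$ near $0\in\R^3$, and set
\[
b(y)=\begin{cases}y\log^2y&\text{for }y>0,\\0&\text{for }y\le0,\end{cases}\qquad f=(1-b^2)^{-1/2},\qquad q=bf^2 .
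\]
Then $q$ and $f'=bb'f^3$ belong to $C^{0,\alpha}$ for every $\alpha<1$. Since $1/q$ is integrable at $0^+$, the equation $\varphi'=q(\varphi)$ has a solution which vanishes for $x\le0$ and is positive for $x>0$. Let
\[
T=\cur{\{y=0\}}+\cur{\{y=\varphi(x)\}},
\]
with both sheets oriented by $dx\wedge dz$. Its singular set is $\{x=y=0\}$, and on both sheets $dy=q\,dx$.

For (i), take $g=f^2dx^2+dy^2+dz^2$. This metric is induced by the embedding
\[
(x,y,z)\mapsto\Big(f(y)\cos x,\ f(y)\sin x,\ \int_0^y\sqrt{1-f'^2},\ z\Big).
\]
The form $dx+b\,dy$ is exact and has unit $g$-length. Its dual vector $(f^{-2},b,0)$ is tangent to both sheets. Hence the closed continuous form $(dx+b\,dy)\wedge dz$ calibrates $T$, and $T$ is area minimizing.

For (ii), use the form $(1+q^2)^{-1/2}(dx+q\,dy)\wedge dz$. For (iii), use the form $dx\wedge dz$ and the metric $dx^2+(dy-q\,dx)^2+dz^2$.

\end{document}
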